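\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage{tikz}
\usepackage{hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{intromain}{Theorem~\ref{thm:main}}
\newtheorem*{introcore}{Theorem~\ref{thm:core}}
\newtheorem*{introwheel}{Theorem~\ref{thm:wheel}}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\VVV}{\mathcal{V}}
\newcommand{\TTT}{\mathcal{T}}
\newcommand{\bw}{{\boldsymbol{\omega}}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rot}{\mathsf{rot}}
\newcommand{\pr}{\mathsf{pr}}
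\newcommand{\hi}{\mathrm{hi}}
\newcommand{\lo}{\mathrm{lo}}

\title[Rotation-invariant web bases in every Lie type]{Periodic crystal words, wheels and rotation-invariant web bases in every Lie type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\g$ be any simple complex Lie algebra and let $q$ be an indeterminate. We define a finite set $\VVV(\g)$ of vertices, and for every tensor product of fundamental $U_q(\g)$-modules we construct a basis of the invariant tensors which consists of planar webs with vertices in $\VVV(\g)$. Rotation permutes the basis diagrams, and it does so by promotion of the crystal words that index them. A basis web with $n$ boundary points has $O(n^2)$ vertices.

The construction is uniform in $\g$, and rests on two facts about words that are fixed by a power of promotion. First, local moves which respect the symmetry reduce such a word to one whose period contains each fundamental weight at most once. Second, if the symmetry has large order, then the reduced words are exactly the limits at $q=0$ of webs formed by a ring of identical vertices.
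\end{abstract}

\maketitle

\section{Introduction}

The invariants of $\mathfrak{sl}_2$ in a tensor power of its two-dimensional module have a basis of noncrossing matchings, the diagrams of the Temperley--Lieb category. Cycling the tensor factors turns one such matching into another. Kuperberg~\cite{Kuperberg} found bases with the same feature for the quantum groups of types $A_2$, $B_2$ and $G_2$. Their elements are planar graphs, called \emph{webs}, whose edges stand for fundamental representations and whose vertices stand for intertwiners. The problem of extending these bases to higher rank goes back to his paper. It is also of combinatorial interest, since Petersen, Pylyavskyy and Rhoades~\cite{PPR} showed that rotation of $\mathfrak{sl}_3$ webs is promotion of rectangular tableaux.

Two partial answers are available in considerable generality.
\begin{enumerate}[itemsep=1ex]
\item There are bases of webs which are grown from a chosen boundary point. In type $A$, where the web category is presented in~\cite{CKM}, they were constructed by Westbury~\cite{WestburyGL}, Fontaine~\cite{Fontaine} and Elias~\cite{Elias}. These bases are generally not preserved by rotation.
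\item In every type there are bases which are preserved by rotation, up to sign: Lusztig's dual canonical basis~\cite[Section 28.2]{Lusztig} and the Satake basis~\cite{FK}. Rotation acts on them by promotion~\cite{FK,WestburyCSP}, but their elements are not given as diagrams.
\end{enumerate}
It has been much harder to have both properties at once. Gaetz, Pechenik, Pfannerer, Striker and Swanson~\cite{GPPSS} achieved this for $U_q(\mathfrak{sl}_4)$, and Fraser~\cite{Fraser} for $\mathfrak{sl}_r$ in Pl\"ucker degree two. For tensor powers of the vector representation of a symplectic group, Rubey and Westbury~\cite{RW} gave a rotation-invariant basis of matchings with restricted crossings; see also~\cite{PRW}. We know of no published construction which covers all products of fundamental representations for the series $B$, $C$ and $D$, or for $F_4$, $E_6$, $E_7$ and $E_8$.

This paper treats all types together, for generic $q$. Since there is no standard list of web vertices for a general simple Lie algebra $\g$, choosing one is part of the problem. We ask for a set of vertices $\VVV(\g)$ and a family of planar webs built from them such that:
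\begin{enumerate}[itemsep=1ex,label=(\roman*)]
\item $\VVV(\g)$ is finite and does not depend on the boundary;
\item the webs with a given boundary form a basis of the corresponding space of $U_q(\g)$-invariants; and
\item the family is closed under rotation of diagrams.
\end{enumerate}

We define $\VVV(\g)$ in Section~\ref{sec:vertices}. Its basic members are the \emph{ladders}, one for each irreducible summand of a product of two fundamental modules. These are modelled on the elementary light ladders of~\cite{Elias}, and at $q=0$ they become plactic relations in the sense of Littelmann~\cite{Littelmann}. The remaining vertices, \emph{spokes} and \emph{hubs}, occur only at the center of a web which has a nontrivial symmetry. Our webs are indexed by \emph{closed words}, the highest weight elements of weight zero in tensor products of fundamental crystals. These carry an action of promotion $\pr$, recalled in Section~\ref{sec:promotion}.

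\begin{intromain}
For every simple Lie algebra $\g$, one can assign to each closed word $b$ a web $W_b$ with vertices in $\VVV(\g)$ so that the webs with a given boundary form a $\QQ(q)$-basis of the invariant tensors, and the rotation of $W_b$ is $W_{\pr(b)}$.
\end{intromain}

Corollary~\ref{cor:clasped} extends this to boundaries labelled by arbitrary irreducible modules.

The usual way to prove that a family of webs is a basis is triangularity, for an order which depends on a base point. We use the crystal lattice instead, which is preserved by rotation. Say that a web \emph{represents} $b$ if its value at $q=0$ is $\pm b$. Any choice of one representing web for each closed word gives a basis, and so it is enough to represent one word from each orbit of promotion. For a free orbit this is easy. The real task is to represent a word which is fixed by a rotation of order $m$ by a web which is fixed by the same rotation, without enlarging the set of vertices as $m$ or the period grows.

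In Section~\ref{sec:core} we bound the period. Call a periodic word a \emph{core} if its period has no repeated fundamental weight and lies in the Cartan component.

\begin{introcore}
Every $m$-periodic word can be brought to an $m$-periodic core by promotions and by ladder moves applied simultaneously in all $m$ periods.
\end{introcore}

In Section~\ref{sec:wheel} we handle cores of large order. A \emph{wheel} is a ring of $m$ copies of one spoke. We find its value at $q=0$ with a transfer operator, a device that we borrow from the theory of finitely correlated states~\cite{FNW}. Here $m_0$ is an explicit constant depending only on $\g$.

\begin{introwheel}
If $m\ge m_0$, then every $m$-periodic word whose period is nonempty and has no repeated fundamental weight is represented by a wheel of order $m$.
\end{introwheel}

Only finitely many cores are left over, and these are the hubs.

We should be clear about what is not proved. Our bases are bases over $\QQ(q)$, and we make no claim about integral forms or about the specialization $q=1$. We do not give defining relations among webs, and the construction involves choices. Finally, in types $A$ and $C$ our vertices are not the trivalent generators of~\cite{CKM} and~\cite{BERT}, but linear combinations of webs in those generators. Theorem~\ref{thm:main} therefore does not address the form of the problem in which those generators are prescribed.

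\section{Preliminaries}

This section fixes our conventions for crystal bases (Section~\ref{sec:crystals}), webs (Section~\ref{sec:webs}) and promotion (Section~\ref{sec:promotion}).

\subsection{Quantum groups and crystal bases}
\label{sec:crystals}

Let $\g$ have simple roots $\alpha_i$, fundamental weights $\varpi_i$, longest Weyl group element $w_0$ and Coxeter number $h$. Write $\rho$ and $\rho^\vee$ for the half sums of the positive roots and coroots. Normalize the invariant form so that $(\alpha,\alpha)=2$ for short roots, and let $q_i=q^{(\alpha_i,\alpha_i)/2}$. The $\QQ(q)$-algebra $U_q(\g)$ has generators $E_i,F_i,K_i^{\pm1}$ and coproduct
\[
\Delta(E_i)=E_i\otimes K_i^{-1}+1\otimes E_i,\qquad
\Delta(F_i)=F_i\otimes 1+K_i\otimes F_i,\qquad
\Delta(K_i)=K_i\otimes K_i .
\]
All modules are finite dimensional and of type $1$. We write $V(\lambda)$ for the irreducible module of highest weight $\lambda$, and $\Inv(M)$ for the invariants of $M$.

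Let $A\subseteq\QQ(q)$ be the ring of functions regular at $q=0$. A crystal basis of $M$ consists of an $A$-lattice $L(M)$ and a $\QQ$-basis $B(M)$ of $L(M)/qL(M)$, on which there are operators $\tilde e_i,\tilde f_i$ with string lengths $\varepsilon_i,\varphi_i$. For $v\in L(M)$, let $\bar v$ be its class modulo $q$. We will use three results of Kashiwara~\cite{Kashiwara}.
\begin{enumerate}[itemsep=1ex,label=(K\arabic*)]
\item Each $V(\lambda)$ has a crystal basis $(L(\lambda),B(\lambda))$, and every element of $B(\lambda)$ is obtained from the highest one by applying operators $\tilde f_i$. A tensor product of crystal bases is a crystal basis. On $x\otimes y$, the operator $\tilde f_i$ acts on $x$ if $\varphi_i(x)>\varepsilon_i(y)$ and on $y$ otherwise, while $\tilde e_i$ acts on $x$ if $\varphi_i(x)\ge\varepsilon_i(y)$ and on $y$ otherwise.
\item Every module with a crystal basis is isomorphic to a direct sum of modules $V(\lambda)$ by an isomorphism which respects lattices and crystals.
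\item There is an anti-automorphism $\tau$ of $U_q(\g)$ such that each $V(\lambda)$ has a symmetric bilinear form with $(uv,v')=(v,\tau(u)v')$. Distinct weight spaces are orthogonal, $(L(\lambda),L(\lambda))\subseteq A$, and $B(\lambda)$ is orthonormal at $q=0$. The product forms on tensor products have the same properties.
\end{enumerate}

For a connected component $C$ of a crystal, let $\hi(C)$ and $\lo(C)$ be its highest and lowest elements. By (K1), $x\otimes y$ is highest if and only if $x$ is highest and $\varepsilon_i(y)\le\langle\wt x,\alpha_i^\vee\rangle$ for all $i$. By (K2), given isomorphic components $C\subseteq B(M)$ and $C'\subseteq B(M')$, there is a lattice-preserving module map $M\to M'$ which at $q=0$ is the isomorphism $C\to C'$ on $C$ and is zero on all other components. We call it a \emph{lift} of $C\to C'$.

An element of $B(M)$ is \emph{closed} if it is highest of weight zero. Again by (K2), the image of $\Inv(M)\cap L(M)$ modulo $q$ is the span of the closed elements, and there are $\dim\Inv(M)$ of them.

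A \emph{type} is a possibly empty sequence $\bw=(\omega_1,\ldots,\omega_n)$ of fundamental weights. Let
\[
V_\bw=V(\omega_1)\otimes\cdots\otimes V(\omega_n),\qquad
|\bw|=\omega_1+\cdots+\omega_n,\qquad
\hgt(\bw)=\langle|\bw|,2\rho^\vee\rangle,
\]
so that $\hgt(\bw)\ge n$. Write $(L_\bw,B_\bw)$ for the crystal basis of $V_\bw$. We refer to elements of $B_\bw$ as \emph{words} of type $\bw$ and to their tensor factors as \emph{letters}. The \emph{Cartan component} of $B_\bw$ is the one of highest weight $|\bw|$, and a word in this component is called \emph{Cartan}. For each dominant weight $\lambda$ we fix a type $\bt(\lambda)$ with $|\bt(\lambda)|=\lambda$.

By (K1), a crystal operator applied to a word either fixes a given segment of consecutive letters or acts on it by the same operator. This gives an observation that we will use often.
\begin{equation}
\label{eq:segments}
\text{The component containing a segment of a word is preserved by $\tilde e_i$ and $\tilde f_i$.}
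\end{equation}
In particular, every segment of a Cartan word is Cartan.

\subsection{Webs}
\label{sec:webs}

For a weight $\xi$, let
\[
\kappa(\xi)=(-1)^{\langle\xi,2\rho^\vee\rangle}q^{(2\rho,\xi)},
\]
and let $\kappa$ also denote the operator which multiplies the $\xi$-weight space of a module by $\kappa(\xi)$. The square of the antipode is conjugation by $\kappa^{-1}$, so $\kappa^{-1}$ makes the category of modules pivotal. In this structure, closing a strand on the left is the partial trace weighted by $\kappa$, and closing it on the right is the partial trace weighted by $\kappa^{-1}$. Both operations take module maps to module maps. Carrying the first leg of an invariant around to the last position is the map
\begin{equation}
\label{eq:rot}
\rot_{M,M'}:\Inv(M\otimes M')\longrightarrow\Inv(M'\otimes M),\qquad x\otimes y\longmapsto y\otimes\kappa x .
\end{equation}
On $\Inv(V_\bw)$ we write $\rot$ for the map which moves the first factor. Then $\rot^s$ moves the first $s$ factors, and $\rot^n$ is the identity.

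A \emph{vertex} is a module map $V_{\bw'}\to V_{\bw}$, drawn with incoming edges labelled by $\bw'$ and outgoing edges labelled by $\bw$. A \emph{web of type $\bw$} is an oriented graph embedded in a disk, assembled from vertices by joining edges with equal labels, with outgoing edges $\omega_1,\ldots,\omega_n$ ending at boundary points $1,\ldots,n$ in clockwise order. Edges do not cross, and webs are taken up to isotopy. By the graphical calculus of pivotal categories~\cite[Chapter 2]{TV}, a web $W$ has a value $[W]\in\Inv(V_\bw)$. If a vertex has no incoming edges and is fixed by $\rot^s$, then turning it by $s$ steps does not affect any value, and we do not distinguish the resulting diagrams.

The \emph{rotation} $\rot(W)$ is the same diagram with the boundary renumbered so that the second point becomes the first. It satisfies $[\rot(W)]=\rot[W]$.

\subsection{Promotion}
\label{sec:promotion}

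Every closed element of $B(M)\otimes B(M')$ has the form $\hi(C)\otimes\lo(D)$, where $C$ and $D$ are the crystals of dual irreducible summands. The next result is the $q=0$ case of a theorem of Lusztig~\cite[Section 28.2]{Lusztig}; see also~\cite{WestburyCSP}. We prove it here because the signs and powers of $q$ depend on conventions.

\begin{prop}
\label{prop:rot}
The map $\rot_{M,M'}$ preserves crystal lattices, and at $q=0$ it is given by
\begin{equation}
\label{eq:promotion}
\hi(C)\otimes\lo(D)\longmapsto\hi(D)\otimes\lo(C).
\end{equation}
\end{prop}

\begin{proof}
Since~\eqref{eq:rot} is natural in $M$ and $M'$, by (K2) we may take $M=V(\lambda)$ and $M'=V(-w_0\lambda)$. A reduced word for $w_0$ gives a chain of extremal weights from $\lambda$ down to $w_0\lambda$, with steps $\xi\to s_i\xi$ for which $k=\langle\xi,\alpha_i^\vee\rangle\ge0$. Starting from the two highest weight vectors, define $v_\xi\in M$ and $v'_{-\xi}\in M'$ along this chain by
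\[
v_{s_i\xi}=F_i^{(k)}v_\xi\qquad\text{and}\qquad v'_{-\xi}=F_i^{(k)}v'_{-s_i\xi}.
\]
These vectors reduce to crystal elements, and each spans its weight space. Hence the invariant $c$ with coefficient $1$ at $v_\lambda\otimes v'_{-\lambda}$ lies in the lattice and reduces to the closed element. The same holds with the factors exchanged. It therefore suffices to show that the coefficient of $v_{w_0\lambda}\otimes v'_{-w_0\lambda}$ in $c$ is $\kappa(w_0\lambda)^{-1}=\kappa(\lambda)$.

At a step $\xi\to s_i\xi$, the component of $c$ in the tensor product of the two $i$-strings has the form $\sum_a c_a\,F_i^{(a)}v_\xi\otimes F_i^{(k-a)}v'_{-s_i\xi}$. It is killed by $F_i$, which gives
\[
c_{a+1}=-q_i^{\,2a+2-k}\,\frac{[a+1]_{q_i}}{[k-a]_{q_i}}\,c_a,
\qquad\text{and so}\qquad c_k=(-q_i)^kc_0 .
\]
Over the whole chain, $k$ takes the values $\langle\lambda,\beta^\vee\rangle$ for the positive roots $\beta$, and $q_i^k$ takes the values $q^{(\lambda,\beta)}$. The product of the factors $(-q_i)^k$ is thus $\kappa(\lambda)$.
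\end{proof}

\emph{Promotion} is the map $\pr$ on closed words induced by $\rot$. It rotates the type by one step, and $\pr^s$ is given by~\eqref{eq:promotion} with $M$ the product of the first $s$ factors. By~\eqref{eq:segments}, a segment of $b$ which does not straddle positions $s$ and $s+1$ lies in the same component as the corresponding segment of $\pr^s(b)$.

Say that a web $W$ of type $\bw$ \emph{represents} a closed word $b\in B_\bw$ if $[W]\in L_\bw$ and $\overline{[W]}=\pm b$.

\begin{lem}
\label{lem:transversal}
If $W$ represents $b$, then $\rot^{\pm1}(W)$ represents $\pr^{\pm1}(b)$. If one representing web is chosen for each closed word of type $\bw$, then their values form a basis of $\Inv(V_\bw)$.
\end{lem}

\begin{proof}
The first claim follows from Proposition~\ref{prop:rot}. For the second, a linear relation among the values could be scaled to have coefficients in $A$, not all in $qA$. It would then reduce to a relation among distinct crystal elements. So the values are independent, and there are $\dim\Inv(V_\bw)$ of them.
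\end{proof}

\section{The set $\VVV(\g)$}
\label{sec:vertices}

In this section we list our vertices. Two of the three families are attached to symmetric words, so we begin with these.

Let $\bw$ be a type of length $s$, and let $\bw^m$ be the concatenation of $m\ge1$ copies of $\bw$. A word $b$ of type $\bw^m$ is \emph{$m$-periodic}, with \emph{period} $\bw$, if it is closed and $\pr^s(b)=b$. It splits into $m$ \emph{blocks} of type $\bw$. Block $j+1$ of $b$ lies in the same component of $B_\bw$ as block $j$ of $\pr^s(b)=b$, so all of the blocks lie in one component. Similarly, a web $W$ of type $\bw^m$ is \emph{$m$-periodic} if $\rot^s(W)=W$.

A type is \emph{square-free} if no fundamental weight occurs in it twice. There are finitely many square-free types. An $m$-periodic word is a \emph{core} if its period is square-free and its blocks are Cartan. A closed Cartan word is empty, so the only core with $m=1$ is the empty word. Set
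\[
N_0=\lceil h\,(\rho,\rho)\rceil\qquad\text{and}\qquad m_0=2(N_0+1)(2N_0+1).
\]
As $(\rho,\rho)\ge\frac12$, we have $m_0>h$. The set $\VVV(\g)$ consists of the following vertices, where each lift is chosen once and for all.

\begin{enumerate}[itemsep=1ex]
\item \emph{Ladders.} For fundamental weights $\omega,\omega'$ and each component $C$ of $B(\omega)\otimes B(\omega')$ there is one vertex
\[
V_{\bt_C}\longrightarrow V(\omega)\otimes V(\omega'),
\]
a lift of the isomorphism from the Cartan component of $B_{\bt_C}$ to $C$. If $C$ is the Cartan component, we take $\bt_C=(\omega',\omega)$ and call the vertex a \emph{swap}. Otherwise we take $\bt_C=\bt(\nu)$, where $\nu$ is the highest weight of $C$, and call it a \emph{contraction}.

\item \emph{Spokes.} Let $\bw$ be a nonempty square-free type, let $p_0\in B_\bw$ have weight zero, and put $\lambda=\sum_i\varepsilon_i(p_0)\varpi_i$. Then $\hi(B(\lambda))\otimes p_0$ is highest of weight $\lambda$. Let
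\[
\Phi:V(\lambda)\longrightarrow V(\lambda)\otimes V_\bw
\]
be a lift of the isomorphism from $B(\lambda)$ to the component of this element. The spoke of $p_0$ is the vertex $V_{\bt(\lambda)}\to V_{\bt(\lambda)}\otimes V_\bw$ which is $\Phi$ on the summand $V(\lambda)$ and zero on the other summands.

\item \emph{Hubs.} Let $b$ be a nonempty $m$-periodic core with $m<m_0$ and period $\bw$ of length $s$. Choose an invariant $v\in L_{\bw^m}$ with $\bar v=b$. The hub of $b$ is the vertex
\[
\frac1m\sum_{j=0}^{m-1}\rot^{js}(v)\in\Inv(V_{\bw^m}),
\]
which has no incoming edges. It is fixed by $\rot^s$ and reduces to $b$.
\end{enumerate}
Each family is finite.

The \emph{wheel of order $m$} on $p_0$ is formed by arranging $m$ copies of the spoke of $p_0$ in a ring, and joining the outgoing edges $\bt(\lambda)$ of each to the incoming edges of the next. The edges $\bw$ run to the boundary. It is an $m$-periodic web. With each line standing for a bundle of parallel edges, a wheel of order $7$ is
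\[
\begin{tikzpicture}[scale=0.8]
\draw[dashed] (0,0) circle (2);
\draw[thick] (0,0) circle (1);
\foreach \j in {0,...,6}{
  \draw[thick,-latex] ({90+360*\j/7}:1) -- ({90+360*\j/7}:2);
  \fill ({90+360*\j/7}:1) circle (3pt);
  \node at ({90+360*\j/7}:2.3) {$\scriptstyle \bw$};}
\node at (0,-0.65) {$\scriptstyle \bt(\lambda)$};
\end{tikzpicture}.
\]

\begin{rem}
Some vertices of large valence cannot be avoided. Let $\g=\mathfrak{sl}_r$ with $r\ge3$, and consider a web of type $(\varpi_1)^r$ with nonzero value which is preserved by the rigid rotation through $2\pi/r$. Its faces can be labelled by weights modulo the root lattice so that crossing an edge from left to right adds the label of the edge. The rotation adds $\pm\varpi_1$ to every face label, so it fixes no face. It fixes no edge either, and hence the center is a vertex whose valence is a multiple of $r$.
\end{rem}

\section{Rotation-invariant bases}
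\label{sec:main}

In this section we prove our main theorem. The proof depends on two results about periodic words, which we state here and establish in Sections~\ref{sec:core} and~\ref{sec:wheel}.

Suppose that two adjacent letters of a word form an element of a component $C\subseteq B(\omega)\otimes B(\omega')$. A \emph{ladder move} replaces them by the corresponding Cartan word of type $\bt_C$. The move is a swap or a contraction according to the ladder of $C$. A swap preserves the height of the type, and a contraction lowers it by at least $2$. A \emph{periodic move} on an $m$-periodic word performs a ladder move at the same two positions inside every block.

\begin{lem}
\label{lem:move}
A periodic move takes an $m$-periodic word $b$ to an $m$-periodic word $b'$. If $b'$ is represented by an $m$-periodic web, then attaching $m$ ladders to this web gives an $m$-periodic web which represents $b$.
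\end{lem}

\begin{proof}
The blocks of $b$ lie in one component of $B_\bw$, so by~\eqref{eq:segments} the $m$ pairs of letters lie in one component $C$. Thus $b'=\psi^{\otimes m}(b)$, where $\psi$ is an isomorphism from the component containing the blocks to a component of the crystal of the new period. Tensor powers of $\psi$ preserve weights, highest elements and lowest elements. Hence $b'$ is closed, and by~\eqref{eq:promotion} it is $m$-periodic.

Attach a copy of the ladder of $C$ to each block of boundary edges of the given web. The result is $m$-periodic. Ladders preserve lattices and undo the ladder move at $q=0$, so the result represents $b$.
\end{proof}

\begin{thm}
\label{thm:core}
Every $m$-periodic word with period $\bw$ can be brought to an $m$-periodic core by promotions and at most $\frac12\hgt(\bw)^2$ periodic moves.
\end{thm}

\begin{thm}
\label{thm:wheel}
Let $\bw$ be a nonempty square-free type and let $m\ge m_0$. Every $m$-periodic word with period $\bw$ is represented by the wheel of order $m$ on a unique element $p_0\in B_\bw$ of weight zero.
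\end{thm}

Taking these for granted, we can build the basis.

\begin{thm}
\label{thm:main}
Let $\g$ be a simple Lie algebra. One can assign to each closed word $b$ a web $W_b$ of the same type, with vertices in $\VVV(\g)$, so that the following hold.
\begin{enumerate}[itemsep=1ex]
\item For every type $\bw$, the values $[W_b]$ for the closed words $b\in B_\bw$ form a $\QQ(q)$-basis of $\Inv(V_\bw)$.
\item We have $\rot(W_b)=W_{\pr(b)}$ as diagrams.
\item The web $W_b$ represents $b$. It consists of at most $\frac12\hgt(\bw)^2$ ladders, where $\bw$ is the type of $b$, together with at most one hub or wheel. If the orbit of $b$ under promotion is free, then it consists of ladders only.
\end{enumerate}
\end{thm}

\begin{proof}
Assign the empty web to the empty word. Choose one word $b$ from every other orbit of promotion. Let $n$ be its length and $s$ the size of its orbit, so that $b$ is $m$-periodic for $m=n/s$. By Theorem~\ref{thm:core}, promotions and periodic moves bring $b$ to an $m$-periodic core.

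The core is represented by an $m$-periodic web. This is the empty web if the core is empty, as is always the case when $m=1$. Otherwise it is a hub if $m<m_0$, and it is the wheel of Theorem~\ref{thm:wheel} if $m\ge m_0$.

Now undo the steps one at a time, using Lemma~\ref{lem:move} for a periodic move and Lemma~\ref{lem:transversal} for a promotion. We obtain an $m$-periodic web $W_b$ which represents $b$. If $H$ is the height of the type of $b$, the number of ladders used is at most $m\cdot\frac12(H/m)^2\le\frac12H^2$.

Since $\rot^s(W_b)=W_b$, the rule $W_{\pr^j(b)}=\rot^j(W_b)$ is well defined on the orbit of $b$. This gives (2), and Lemma~\ref{lem:transversal} then gives (3) and (1).
\end{proof}

For example, take $\g=\mathfrak{sl}_2$, with letters $+$ and $-$. The only contraction deletes a pair $+-$, and its ladder is a cup. The word
\[
b=(++)(-+)(--)
\]
is $3$-periodic. Its blocks are Cartan, but its period $(\varpi_1,\varpi_1)$ is not square-free. We have $\pr(b)=(+-)(+-)(+-)$, and one periodic contraction empties this word. Hence $W_b$ is the noncrossing matching $\{16,23,45\}$.

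Every irreducible module is a summand of a product of fundamental ones, so the theorem extends to arbitrary boundaries. For each dominant $\lambda$, fix a lift $V_{\bt(\lambda)}\to V(\lambda)$ of the isomorphism from the Cartan component to $B(\lambda)$. Following~\cite{Kuperberg}, call it a \emph{clasp}.

\begin{cor}
\label{cor:clasped}
For dominant weights $\lambda_1,\ldots,\lambda_n$, consider the closed words $b$ of type $\bt(\lambda_1)\cdots\bt(\lambda_n)$ in which each of the $n$ segments is Cartan. The webs $W_b$ with clasps attached form a basis of $\Inv(V(\lambda_1)\otimes\cdots\otimes V(\lambda_n))$. Rotation carries it to the basis for $(\lambda_2,\ldots,\lambda_n,\lambda_1)$.
\end{cor}

\begin{proof}
These words correspond bijectively to the closed elements of $B(\lambda_1)\otimes\cdots\otimes B(\lambda_n)$, and the clasped webs reduce to those elements up to sign. They form a basis by the argument of Lemma~\ref{lem:transversal}. The power of promotion which moves the first segment keeps every segment Cartan, so the last claim follows from Theorem~\ref{thm:main}~(2).
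\end{proof}

\section{Reducing a periodic word to a core}
\label{sec:core}

This section proves Theorem~\ref{thm:core}. We will show that a periodic word which is not a core can be rearranged so as to admit a contraction. Lemma~\ref{lem:inside} finds the contraction inside a block, and Lemma~\ref{lem:across} finds it between two blocks.

For $x\in B_\bw$, define integers $d_i(x)\ge0$ by
\[
|\bw|-\wt x=\sum_i d_i(x)\,\alpha_i .
\]
They are additive over the letters of $x$. If $d_i(x)=0$ then $\varepsilon_i(x)=0$. Write $u_i$ for the highest element of $B(\varpi_i)$. Since $\tilde f_ju_i=0$ for $j\ne i$, it is the only element of $B(\varpi_i)$ with $d_i=0$.

\begin{lem}
\label{lem:depth}
If a word $u_i\otimes z$ is Cartan, then $d_i(z)=0$.
\end{lem}

\begin{proof}
The word is obtained from the highest Cartan word by lowering operators, none of which acts on the first letter. Suppose that $\tilde f_i$ is among them, and that it is first applied to $u_i\otimes z'$. Then $d_i(z')=0$, so $\varepsilon_i(z')=0<1=\varphi_i(u_i)$. By (K1) it acts on the first letter, a contradiction.
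\end{proof}

\begin{lem}
\label{lem:inside}
If a word of length $s$ is not Cartan, then after at most $s-2$ swaps it admits a contraction.
\end{lem}

\begin{proof}
By~\eqref{eq:segments}, ladder moves commute with the crystal operators, so we may assume that the word $x_1\otimes\cdots\otimes x_s$ is highest. It is not Cartan, so there is a first letter $x_a$ which is not highest in its own crystal. Choose $i$ with $\varepsilon_i(x_a)>0$. The prefix $x_1\otimes\cdots\otimes x_a$ is highest, and therefore
\[
\langle\wt x_1+\cdots+\wt x_{a-1},\alpha_i^\vee\rangle\ge\varepsilon_i(x_a)>0 .
\]
Thus one of $x_1,\ldots,x_{a-1}$ is $u_i$. A swap of two highest letters just exchanges them, so at most $s-2$ swaps bring $u_i$ to position $a-1$. As $d_i(x_a)>0$, Lemma~\ref{lem:depth} shows that $u_i\otimes x_a$ is not Cartan.
\end{proof}

\begin{lem}
\label{lem:across}
Let $b$ be an $m$-periodic word with Cartan blocks. Suppose that its period has length at least $2$, and begins and ends with the same weight $\varpi_i$. Then the last two letters of each block of $\pr(b)$ admit a contraction.
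\end{lem}

\begin{proof}
Since $b$ is closed and nonempty, it is not Cartan, and so $m\ge2$. Write the $j$th block of $b$ as $x_j\otimes y_j\otimes x_j'$ with $x_j,x_j'\in B(\varpi_i)$. The word $\pr(b)$ is $m$-periodic, so the final pairs of its blocks lie in a single component. For $j<m$, this is also the component of $x_j'\otimes x_{j+1}$. Suppose for a contradiction that it is the Cartan component.

As $b$ is highest, $x_1=u_i$. If $x_j=u_i$, then Lemma~\ref{lem:depth} applied to the $j$th block gives $d_i(y_j)=d_i(x_j')=0$, so $x_j'=u_i$. For $j<m$, the same lemma applied to $x_j'\otimes x_{j+1}$ then gives $x_{j+1}=u_i$. By induction, $d_i(b)=0$.

On the other hand $\wt b=0$, so $d_i(b)$ is the coefficient of $\alpha_i$ in the nonzero dominant weight $m|\bw|$, where $\bw$ is the period. All entries of the inverse Cartan matrix are positive, so $d_i(b)>0$, a contradiction.
\end{proof}

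\begin{proof}[Proof of Theorem~\ref{thm:core}]
Let $b$ be $m$-periodic with a period of length $s$, and suppose that it is not a core. If its blocks are not Cartan, perform the moves of Lemma~\ref{lem:inside} in every block. If its blocks are Cartan, then some $\varpi_i$ occurs twice in the period. Swaps can be applied anywhere in a Cartan word and keep it Cartan, so at most $s-2$ periodic swaps bring two copies of $\varpi_i$ to the ends of the period. Then promote once, and perform the periodic contraction given by Lemma~\ref{lem:across}.

In both cases we have used fewer than $s$ periodic moves and lowered the height of the period by at least $2$. So we reach a core after at most $\frac12\hgt(\bw)$ rounds. The length of the period never exceeds $\hgt(\bw)$, which gives the bound.
\end{proof}

\section{Wheels at $q=0$}
\label{sec:wheel}

It remains to prove Theorem~\ref{thm:wheel}. Although a spoke preserves crystal lattices, the quantum trace which closes the ring introduces negative powers of $q$. It is thus not clear that the value of a wheel lies in the lattice at all. Section~\ref{sec:transfer} gives the estimate that cancels these powers, Section~\ref{sec:limit} shows that a wheel represents a single word, and Section~\ref{sec:count} shows by counting that no periodic word is missed.

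Fix a nonempty square-free type $\bw$ and an element $p_0\in B_\bw$ of weight zero. Let $\lambda$ and $\Phi$ be as in the definition of its spoke, and abbreviate $\hi=\hi(B(\lambda))$ and $\lo=\lo(B(\lambda))$. Put
\[
N=(2\rho,\lambda)\qquad\text{and}\qquad\delta(x)=(\rho,\lambda-\wt x)\quad\text{for $x\in B(\lambda)$.}
\]
Then $\delta(x)$ is an integer between $0$ and $N$. It is $0$ only for $x=\hi$, and it is $N$ only for $x=\lo$.

We claim that $N\le N_0$. Indeed, $\varepsilon_i(p_0)\alpha_i$ is a weight of $V_\bw$, so $2\varepsilon_i(p_0)$ is at most the largest value of $\langle|\bw|,\beta^\vee\rangle$ over the positive roots $\beta$. Since $\bw$ is square-free, this is at most $\max_\beta\langle\rho,\beta^\vee\rangle=h-1$. Hence $N\le(h-1)(\rho,\rho)\le N_0$.

\subsection{The transfer operator}
\label{sec:transfer}

In this subsection and the next, we extend scalars from $\QQ(q)$ to $\QQ((q))$ and from $A$ to $\QQ[[q]]$. Every element of $1+q\QQ[[q]]$ has a square root of the same form. By (K3) and the Gram--Schmidt process, $B(\lambda)$ and $B_\bw$ therefore lift to orthonormal bases of weight vectors of the lattices. We use the same symbols for these vectors as for the crystal elements.

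The adjoint $\Phi^{T}$ is a module map by (K3), so $\Phi^T\Phi$ is a scalar, and this scalar lies in $1+q\QQ[[q]]$. We rescale $\Phi$ so that $\Phi^T\Phi=1$. This multiplies the value of a wheel by an element of $1+q\QQ[[q]]$, which does not affect what it represents.

Define matrices $M_p$ over $\QQ[[q]]$, for $p\in B_\bw$, by
\[
\Phi(y)=\sum_{x,p}M_p(x,y)\,x\otimes p ,
\]
so that $\sum_pM_p^TM_p=1$. A chain of $j$ spokes sends $y$ to $\sum_x x\otimes g_j(x,y)$, where
\[
g_j(x,y)=\sum_{p_1,\ldots,p_j}(M_{p_1}\cdots M_{p_j})(x,y)\;p_1\otimes\cdots\otimes p_j .
\]

\begin{lem}
\label{lem:sync}
For $j>N$, a chain of $j$ spokes is given at $q=0$ by $y\mapsto\hi\otimes\pi_j(y)$, where $\pi_j:B(\lambda)\to B_{\bw^j}$ is injective. The first block of $\pi_j(y)$ is $p_0$.
\end{lem}

\begin{proof}
At $q=0$, the map $\Phi$ is an embedding of crystals $y\mapsto y^+\otimes\pi(y)$, with $\hi\mapsto\hi\otimes p_0$. Since $\varphi_i(\hi)=\varepsilon_i(p_0)$ for every $i$, any lowering operator applied to $\hi\otimes p_0$ acts on the second factor. So if $y\ne\hi$, then $\wt\pi(y)$ is the negative of a nonempty sum of simple roots. As $\wt y=\wt y^++\wt\pi(y)$, we get $\delta(y^+)<\delta(y)$. After $N$ steps the first factor is therefore $\hi$, and each later step inserts $p_0$ as the first block. A composite of embeddings is injective.
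\end{proof}

The \emph{transfer operator} acts on matrices indexed by $B(\lambda)$ by
\[
\TTT(X)=\sum_pM_pXM_p^T .
\]
It preserves the trace, and it preserves the matrices with entries in $\QQ[[q]]$. Writing $e_{y,y'}$ for the matrix units, we have
\begin{equation}
\label{eq:norm}
\big(g_j(x,y),g_j(x,y)\big)=\TTT^j(e_{y,y})(x,x).
\end{equation}

\begin{lem}
\label{lem:estimate}
If $j\ge(N+1)(2N+1)$, then for all $x,y\in B(\lambda)$ the vector $q^{-\delta(x)}g_j(x,y)$ lies in the crystal lattice, and its reduction modulo $q$ has norm $1$.
\end{lem}

\begin{proof}
We first find a fixed point of $\TTT$. The entry $M_p(x,y)$ vanishes unless $\wt y=\wt x+\wt p$, and so
\[
\TTT(\kappa^{-1})=\kappa^{-1}\sum_p\kappa(\wt p)^{-1}M_pM_p^T .
\]
The sum on the right is the closure of the $V_\bw$ strand of the module map $\Phi\Phi^T$. By Schur's lemma it is a scalar. Comparing traces shows that the scalar is $1$, because $\tr\kappa^{-1}\ne0$. Thus $\TTT$ fixes the diagonal matrix $\Omega=\kappa^{-1}/\tr\kappa^{-1}$. The sign in $\kappa$ is constant on $V(\lambda)$, so
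\begin{equation}
\label{eq:kappa}
\kappa(\wt x)=\pm q^{N-2\delta(x)}
\qquad\text{and}\qquad
\Omega(x,x)\in q^{2\delta(x)}\big(1+q\QQ[[q]]\big).
\end{equation}

By Lemma~\ref{lem:sync}, modulo $q$ the operator $\TTT^{N+1}$ sends $e_{y,y'}$ to $e_{\hi,\hi}$ if $y=y'$ and to $0$ otherwise. It therefore sends each traceless matrix over $\QQ[[q]]$ to $q$ times another such matrix. Applying this $2N+1$ times to $e_{y,y}-\Omega$ gives
\[
\TTT^j(e_{y,y})\equiv\Omega\pmod{q^{2N+1}} .
\]
Since $\delta(x)\le N$, Equations~\eqref{eq:norm} and~\eqref{eq:kappa} show that the squared norm of $g_j(x,y)$ lies in $q^{2\delta(x)}(1+q\QQ[[q]])$. This squared norm is the sum of the squares of the coordinates of $g_j(x,y)$. The lowest order terms of such a sum are positive rational numbers and cannot cancel, so the lemma follows.
\end{proof}

\subsection{The word represented by a wheel}
\label{sec:limit}

We can now evaluate a wheel by cutting it into two long arcs.

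\begin{prop}
\label{prop:wheel}
For $m\ge m_0$, the wheel of order $m$ on $p_0$ represents an $m$-periodic word. Distinct elements $p_0\in B_\bw$ of weight zero give distinct words.
\end{prop}

\begin{proof}
Let $a=\lceil m/2\rceil$ and $c=\lfloor m/2\rfloor$. Both satisfy the hypothesis of Lemma~\ref{lem:estimate}. The wheel is obtained from a chain of $m$ spokes by closing the first strand on the left, so its value is
\[
w=\sum_x\kappa(\wt x)\,g_m(x,x)=\sum_{x,y}\kappa(\wt x)\,g_a(x,y)\otimes g_c(y,x).
\]
By Lemma~\ref{lem:estimate} and Equation~\eqref{eq:kappa}, the term indexed by $(x,y)$ has order of vanishing
\[
\big(N-2\delta(x)\big)+\delta(x)+\delta(y)=\big(N-\delta(x)\big)+\delta(y)
\]
at $q=0$. This is nonnegative, and it is zero only when $x=\lo$ and $y=\hi$. Hence $w$ lies in the crystal lattice and $\bar w$ has norm $1$. By Lemma~\ref{lem:sync}, $g_c(\hi,\lo)$ reduces to $\pi_c(\lo)$. Thus every word in the support of $\bar w$ ends with $\pi_c(\lo)$. Exchanging the roles of $a$ and $c$, every such word also ends with $\pi_a(\lo)$.

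As $w$ is invariant, each word in the support of $\bar w$ is closed. Write one of them as $\hi(C)\otimes\lo(D)$, where the factors have $a$ and $c$ blocks. Then $\lo(D)=\pi_c(\lo)$. The wheel is unchanged by rotating $a$ blocks, so by Proposition~\ref{prop:rot} the word $\hi(D)\otimes\lo(C)$ is also in the support. Therefore $\lo(C)=\pi_a(\lo)$. Both $C$ and $D$ are now determined, so $\bar w$ is a multiple of a single word. Its norm is $1$, so the multiple is $\pm1$.

This word is $m$-periodic because the wheel is. By Lemma~\ref{lem:sync}, its block in position $a+1$ is $p_0$, which proves the last claim.
\end{proof}

\subsection{Counting periodic words}
\label{sec:count}

The final ingredient is a character computation of the kind used for cyclic sieving in~\cite{FK,WestburyCSP}. Let $\operatorname{mult}_\bw(\xi)$ be the multiplicity of $\xi$ as a weight of $V_\bw$, taken to be zero if $\xi$ is not in the weight lattice.

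\begin{lem}
\label{lem:count}
The number of $m$-periodic words with period $\bw$ is
\[
\Big|\sum_{\sigma}\operatorname{sgn}(\sigma)\operatorname{mult}_\bw\Big(\frac{\rho-\sigma\rho}{m}\Big)\Big| ,
\]
where $\sigma$ runs over the Weyl group. If $m>h$, this number is $\operatorname{mult}_\bw(0)$.
\end{lem}

\begin{proof}
Let $s$ be the length of $\bw$. The operator $\rot^s$ on $\Inv(V_{\bw^m})$ has finite order, so its trace is a constant in $\QQ(q)$. By Proposition~\ref{prop:rot}, the value of this constant at $q=0$ is the number of $m$-periodic words.

We compute it again at $q=1$. Take the product of the standard integral forms of the factors of $V_{\bw^m}$, localized at $q=1$. Its invariants form a direct summand which is stable under $\rot^s$. They specialize into the $\g$-invariants of the classical module, and by dimension they specialize onto them. The operator $\rot^s$ specializes to the cyclic shift of the $m$ blocks, times the sign $(-1)^{\langle|\bw|,2\rho^\vee\rangle}$.

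Let $\chi$ be the classical character of one block. The trace of the cyclic shift composed with a group element $g$ is $\chi(g^m)$. So the trace of the shift on the invariants is the multiplicity of the trivial character in $g\mapsto\chi(g^m)$. By Weyl's formula, this is the sum in the statement.

Finally, $|\langle\rho-\sigma\rho,\alpha_i^\vee\rangle|\le h$ for all $i$. If $m>h$, then $(\rho-\sigma\rho)/m$ is a weight only when $\sigma=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wheel}]
By Proposition~\ref{prop:wheel}, the wheels of order $m$ represent $\operatorname{mult}_\bw(0)$ distinct $m$-periodic words with period $\bw$. Since $m\ge m_0>h$, Lemma~\ref{lem:count} shows that there are no others.
\end{proof}

\begin{rem}
Lemma~\ref{lem:count} does not use the assumption that $\bw$ is square-free. By Theorem~\ref{thm:main}, it therefore counts the basis webs of any type which have a given rotational symmetry. It also shows that wheels and $m$-periodic words are equinumerous as soon as $m>h$. This suggests that $m_0$ could be lowered to $h+1$, but the estimate in Lemma~\ref{lem:estimate} is too coarse to prove it.
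\end{rem}

\end{document}
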